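\documentclass[12pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\env}{\mathfrak e}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\title[Radiation reaction for dark solitons]{Radiation reaction for dark solitons in a slowly varying potential well}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
A dark soliton of the one-dimensional Gross--Pitaevskii equation
oscillates in a potential well of width $h^{-1}$ and emits sound as it
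accelerates. Formal asymptotics predict that this loss makes the
oscillations grow. We prove the prediction on the time scale $h^{-2}$,
over which the soliton completes of order $h^{-1}$ oscillations and
loses an order-one amount of energy. As $h\to0$, its depth follows an
autonomous differential equation driven by the power radiated in a linear
acoustic problem. This power is comparable to a Larmor expression, and
the oscillations reach the rim of the well in finite rescaled time.
The result covers all smooth, compactly supported single wells that less
than double the background density, and all initial perturbations that
tend to zero in energy. The proof removes the soliton by a time-dependent
Darboux transformation and applies two virial estimates to the radiation.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Gross--Pitaevskii equation with a slowly varying
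potential,
\begin{equation}\label{E:GP}
iu_t+u_{xx}+2(\rho-|u|^2)u=0,\qquad \rho(x)=R(hx),\qquad 0<h\ll1 .
\end{equation}
The potential is $1-R$, and $R$ is the local background density.
We assume that the potential is a single well:
\begin{equation}\label{E:well}
\begin{gathered}
R\in C^\infty(\mathbb R),\qquad R=1\text{ outside }(-1,1),\qquad
1<R_{\max}:=\max R<2,\\
R'\text{ has exactly one zero in }(-1,1).
\end{gathered}
\end{equation}
The conserved energy is
\[
E(u)=\int e(u)\,dx,\qquad e(u)=|u_x|^2+(|u|^2-\rho)^2 .
\]
On a constant background $\rho=\kappa^2+\lambda^2$, the dark soliton
\[
q_{\kappa,\lambda}(y)=\kappa\tanh(\kappa y)+i\lambda
\]
travels with velocity $2\lambda$ and has energy $\frac83\kappa^3$.
We call $\kappa>0$ its depth. The soliton is black when $\lambda=0$.

Holmer and Malik \cite{HM1,HM2} developed virial estimates in order to
follow a dark soliton and its radiation through a slowly varying medium.
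Their work concerns times during which the emitted energy is small.
We ask what the emission does to the soliton once it has accumulated.

In the variables $z=hx$, $\tau=ht$, the leading motion is given by
\begin{equation}\label{E:Newton}
A'=2\Lambda,\qquad \Lambda'=R'(A).
\end{equation}
This system conserves $\kappa=(R(A)-\Lambda^2)^{1/2}$. For each
$\kappa\in\mathcal J:=(1,\sqrt{R_{\max}})$ it has one periodic orbit, up
to time translation. Along that orbit put $B=\arctan(\Lambda/\kappa)$.
The phase jump across the soliton is $2B-\pi$, and its variation is a
source for the density and phase-gradient perturbations $hG$ and $hK$:
\begin{equation}\label{E:acoustic}
\begin{gathered}
G_\tau+2(RK)_z=0,\qquad K_\tau+2G_z=-2B'(\tau)\,\delta(z-A(\tau)),\\
K=\pm G\quad\text{for }\pm z\geq1 .
\end{gathered}
\end{equation}
The second line says that the waves are outgoing.
Proposition~\ref{P:power} provides a unique periodic solution
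$(G_\kappa,K_\kappa)$. With $\av$ denoting the mean over a period, the
radiated power is
\begin{equation}\label{E:power}
\mathcal P(\kappa)=4\av\bigl(G_\kappa^2|_{z=1}+G_\kappa^2|_{z=-1}\bigr).
\end{equation}
It is a positive continuous function on $\mathcal J$.

\begin{theorem}[Radiation reaction]\label{T:main}
Assume \eqref{E:well}, and let $\kappa_0\in\mathcal J$ and
$\kappa_0^2+\Lambda_0^2=R(A_0)$. The solution of
\begin{equation}\label{E:law}
\frac{d}{ds}\Bigl(\frac83\hat\kappa^3\Bigr)=-\mathcal P(\hat\kappa),
\qquad \hat\kappa(0)=\kappa_0,
\end{equation}
decreases to $1$ at a finite time $s_*$. Let $u=u^h$ be finite-energy
solutions of \eqref{E:GP} such that, as $h\to0$,
\begin{equation}\label{E:data}
u(A_0/h+\cdot\,,0)\longrightarrow q_{\kappa_0,\Lambda_0}
\ \text{ locally uniformly},\qquad E(u)\longrightarrow\tfrac83\kappa_0^3 .
\end{equation}
Fix $0<S<s_*$. For small $h$ there are $C^1$ functions $a(t)$, $\lambda(t)$
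and $\kappa(t)=(R(ha)-\lambda^2)^{1/2}$, with
$(ha(0),\lambda(0))\to(A_0,\Lambda_0)$, such that the following limits hold
uniformly for $0\leq t\leq Sh^{-2}$. The depth obeys \eqref{E:law}:
\begin{equation}\label{E:main-law}
\kappa(t)-\hat\kappa(h^2t)\longrightarrow0 .
\end{equation}
The oscillation obeys \eqref{E:Newton}:
\begin{equation}\label{E:main-Newton}
\dot a-2\lambda\longrightarrow0,\qquad
h^{-1}\dot\lambda-R'(ha)\longrightarrow0 .
\end{equation}
The soliton keeps its shape: for every $L>0$,
\begin{equation}\label{E:main-shape}
\begin{gathered}
\inf_{\theta\in\mathbb R}\|u(a+\cdot\,,t)-e^{i\theta}q_{\kappa,\lambda}\|_{H^1(-L,L)}
\longrightarrow0,\\
\bigl\||u|^2-\rho+\kappa^2\sech^2(\kappa(x-a))\bigr\|_{L^\infty(\mathbb R)}
\longrightarrow0 .
\end{gathered}
\end{equation}
\end{theorem}

The datum $(\rho/R(A_0))^{1/2}q_{\kappa_0,\Lambda_0}(x-A_0/h)$ satisfies
\eqref{E:data}, as does any perturbation of it that tends to zero in $H^1$.
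No rate, spatial decay, or preparation of the sound field is required.
The soliton becomes black twice in each oscillation.

The turning points of the orbit solve $R(z)=\kappa^2$, so they move
outward as $\kappa$ decreases. Thus no compact part of the well confines
the soliton. Corollary~\ref{C:exit} gives the time at which it first
reaches a given point. Proposition~\ref{P:power} also compares
$\mathcal P$ with the Larmor expression
\begin{equation}\label{E:Larmor}
\mathcal P_0(\kappa)=\av\frac{(A'')^2}{2\sqrt{R(A)}},
\end{equation}
the squared acceleration divided by the local sound speed. The ratio
$\mathcal P/\mathcal P_0$ tends to $1$ as $R_{\max}\to1$. For a fixed well,
the difference is due to the reflection of sound by the well itself.

\subsection{Soliton motion and sound emission: historical context}
The law \eqref{E:Newton} was derived formally by Busch and Anglin
\cite{BA} and by Konotop and Pitaevskii \cite{KP}. Pelinovsky, Kivshar and
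Afanasjev \cite{PKA} obtained a radiative loss quadratic in the
acceleration for unstable dark solitons in a homogeneous medium. Parker,
Proukakis, Leadbeater and Adams \cite{PPLA} observed such a loss
numerically in a well from which sound can escape, which is the setting
considered here. Formal second-order theories for trapped solitons are due
to Pelinovsky, Frantzeskakis and Kevrekidis \cite{PFK} and to
Wadkin-Snaith and Gangardt \cite{WG}. The mechanism and the Larmor form
of the loss come from these papers.

Without a potential, dark solitons are asymptotically stable in the energy
space \cite{BGS,GS}; the estimates of \cite{HM1} make this quantitative for
gray solitons. For small decaying potentials, Pelinovsky and Kevrekidis
\cite{PK} analyzed the spectral instability of pinned black solitons.
The closest dynamical theorem is that of Holmer and Malik \cite{HM2}.
They couple a slowly varying field to the momentum density and follow a
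gray soliton up to times of order $h^{-1}\log(1/h)$, as long as it stays
away from the black state. On times of order $h^{-1}$ they identify the
emitted sound through a point-source system analogous to
\eqref{E:acoustic}. On those time scales the radiation does not affect the
leading motion. We know of no earlier proof of a law such as \eqref{E:law}
for dark solitons.

For bright solitons in slowly varying potentials, particle dynamics were
justified in \cite{FGJS,HZ}. Rigorous results on radiation damping in other
settings include that of Soffer and Weinstein \cite{SW}, for small
oscillations under a Fermi golden rule hypothesis, and that of Kunze and
Spohn \cite{KS}, for a rigid charge coupled to a linear field.

\subsection{The Darboux transformation and the two virial estimates}
The soliton corresponds to an eigenvalue $\lambda(t)$ of the
Zakharov--Shabat operator \cite{ZS}. At each time we remove this eigenvalue
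by double commutation; see \cite{Te} for this classical construction.
Related transformations were used for soliton stability by Merle and Vega
\cite{MV} and by Mizumachi and Pelinovsky \cite{MP}. Although the potential
makes $\lambda$ vary, the transformed field $v$ satisfies \eqref{E:GP} with
an explicit forcing term. The construction is regular at $\lambda=0$, and
$E(u)=E(v)+\frac83\kappa^3+o(1)$. The problem becomes one of computing
the work that the forcing does on $v$.

An interior virial estimate shows that the energy of $v$ near the well is
$O(h)$ on average in time. To identify the work, we must also exclude waves
returning from far away. This is a nonlinear question. The radiated energy
is of order one, and the emitted waves steepen on the same time scale
$h^{-2}$.

Energy and momentum alone do not settle it. Their natural combination
reduces on long outgoing waves to the KdV Hamiltonian, which has no sign.
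Our exterior virial adds a third conserved density, defined through a
Riccati equation in the spirit of \cite{KV,KL}. The new combination reduces
to the next KdV invariant, $\int(q_{xx}^2+10qq_x^2+5q^4)$. That combinations
of Gross--Pitaevskii invariants reduce to KdV invariants was observed in
\cite{BGSS}. We prove coercivity of our combination at energy regularity
by an explicit sum of squares. This keeps the amplitude of the radiation
small and excludes incoming waves.

\subsection{Why deep wells are excluded}
On a trapped orbit $\Lambda^2<R_{\max}-1$. The condition $R_{\max}<2$
therefore keeps the soliton slower than sound at infinity, and keeps
$\lambda$ in the spectral gap $(-1,1)$. For a fast soliton in a deeper
well, the transformation would have to be localized. We do not treat that
case, nor confining traps, from which sound cannot escape. The proof uses
the cubic nonlinearity. It gives no rate in \eqref{E:main-law} and does not
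describe the crossing of the separatrix at $s=s_*$.

\subsection{Organization}
Section~\ref{S:power} solves the acoustic problem. Section~\ref{S:Darboux}
removes the soliton and derives the modulation equations.
Sections~\ref{S:interior} and~\ref{S:exterior} contain the two virial
estimates. Section~\ref{S:average} averages the work over many
oscillations, and Section~\ref{S:proof} completes the proof.

\subsection{Disclosure on use of AI}
The proofs and the text of this paper were produced by an AI system.
No step relies on numerical computation or computer algebra.

\section{The acoustic problem and the radiated power}\label{S:power}
Introduce the characteristic variables
\begin{equation}\label{E:Y}
Y_\pm=R^{1/4}(G\pm\sqrt R\,K).
\end{equation}
Then \eqref{E:acoustic} becomes
\begin{equation}\label{E:Y-system}
\Bigl(\partial_z\pm\frac{\partial_\tau}{2\sqrt R}\Bigr)Y_\pm
=\frac{R'}{4R}Y_\mp-R^{1/4}B'\delta(z-A),\qquad
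Y_\pm=0\ \text{ for }\mp z\geq1 .
\end{equation}
We seek solutions that have the period of the orbit and finite norm
$\|Y\|^2=\sum_\pm\sup_z\av Y_\pm^2$.

\begin{proposition}[Comparison with the Larmor power]\label{P:power}
For each $\kappa\in\mathcal J$ there is exactly one such solution. The
function $\mathcal P$ is continuous, and
\begin{equation}\label{E:Larmor-bound}
\bigl|\sqrt{\mathcal P}-\sqrt{\mathcal P_0}\bigr|
\leq\frac{\nu}{1-\nu}\sqrt{\mathcal P_0},\qquad
\nu=\frac12\log R_{\max}<\frac12 .
\end{equation}
In particular $\mathcal P>0$. For each $\kappa_0\in\mathcal J$,
\[
s_*=\int_1^{\kappa_0}\frac{8\kappa^2}{\mathcal P(\kappa)}\,d\kappa<\infty .
\]
\end{proposition}
\begin{proof}
Let $Y^0$ solve \eqref{E:Y-system} with the term $R'Y_\mp/4R$ omitted. The
characteristics are labeled by $\tau\mp\int_0^z(2\sqrt R)^{-1}$. Along
$z=A(\tau)$ this label has derivative $1\mp\sin B>0$. Each characteristic
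thus meets the orbit once, and there $Y^0_\pm$ jumps from zero to a value of
modulus $R^{1/4}|B'|/(1\mp\sin B)$. It follows that
\[
\sup_z\av(Y^0_\pm)^2=\av(Y^0_\pm)^2\big|_{z=\pm1}
=\av\frac{\sqrt{R(A)}\,(B')^2}{1\mp\sin B}.
\]
Since $B'=\kappa R'(A)/R(A)$, $\cos B=\kappa/\sqrt{R(A)}$ and $A''=2R'(A)$,
the sum over the two signs is $\mathcal P_0$.

The full problem is $Y=Y^0+\mathcal KY$, where $(\mathcal KY)_\pm$ is the
integral of $R'Y_\mp/4R$ along the characteristic starting at $z=\mp1$.
Translations in $\tau$ preserve means, so
$\|\mathcal K\|\leq\int|R'|/4R=\nu$. The Neumann series gives existence,
uniqueness, and $\|Y-Y^0\|\leq\nu(1-\nu)^{-1}\sqrt{\mathcal P_0}$. As
$\mathcal P=\sum_\pm\av Y_\pm^2|_{z=\pm1}$, this proves
\eqref{E:Larmor-bound}. After $\tau$ is rescaled by the period
$\mathsf T(\kappa)$, each term of the series at fixed $z$ is continuous in
$\kappa$ with values in $L^2_\tau$, by strong continuity of translations.
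Hence $\mathcal P$ is continuous.

For $1<\kappa\leq\kappa_0$ the orbit covers $\{R\geq\kappa_0^2\}$ with speed
at most $2$, so $\mathsf T\mathcal P_0$ is bounded below. Moreover
$\int_1^{\kappa_0}2\kappa\mathsf T\,d\kappa$ is the area of the bounded set
$\{1<R(A)-\Lambda^2<\kappa_0^2\}$. Therefore $s_*<\infty$.
\end{proof}

\section{Removal of the soliton and modulation}\label{S:Darboux}
The Cauchy problem is globally well posed in $u(0)+H^1$, with conservation
of energy and persistence of regularity. See \cite{Ga} for $R=1$; the
fixed-point argument is unaffected by a smooth compactly supported
potential. The energy bounds $\|u\|_\infty$ uniformly in $h$ and $t$.
For each $h$, we replace $u$ by a solution with $u_x\in H^\infty$ that stays
within $H^1$ distance $h$ of it on $[0,Sh^{-2}]$. This changes neither the
hypotheses nor the conclusions of Theorem~\ref{T:main}. No estimate below
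depends on higher norms.

For a field $U$ write $g_U=|U|^2-\rho$. Where $U\neq0$, put
$k_U=\Im(U_x/U)$ and $p_U=g_Uk_U$. Let $[U]_{\mathcal O}^2$ be the supremum
of $\int e(U)$ over unit intervals contained in $\mathcal O$. Fix
\[
\sqrt{R_{\max}-1}<\mu_*<1,\qquad c_0=\tfrac14\sqrt{1-\mu_*^2}.
\]
Constants may depend on $R$, $\kappa_0$ and $S$, but not on $h$ or $t$.

\subsection{Polar variables for the spectral problem}
Let
\[
L_U=\begin{bmatrix}-i\partial_x&U\\ \bar U&i\partial_x\end{bmatrix}.
\]
If $L_U\psi=\mu\psi$ with $\mu$ real, then $|\psi_1|^2-|\psi_2|^2$ is
constant and $(\bar\psi_2,\bar\psi_1)$ is another solution. A solution that
is square integrable at a given end of the line is unique up to a factor,
since Wronskians are constant. It can therefore be written as
$2^{-1/2}|\psi|(e^{i\vartheta/2},e^{-i\vartheta/2})$. With $b=\vartheta_x/2$
and $w=|\psi|_x/|\psi|$, the spectral equation is equivalent to the first
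identity below, and the second is its derivative:
\begin{equation}\label{E:polar}
U=e^{i\vartheta}(\mu-b+iw),\qquad
U_x=e^{i\vartheta}\bigl(-b_x-2bw+i(w_x+2b(\mu-b))\bigr).
\end{equation}

\begin{lemma}[Decaying solutions]\label{L:Weyl}
There is $\delta_0>0$ with the following property. Let $|\mu|\leq\mu_*$,
$h\leq\delta_0$, $\mathcal O=(-\infty,x_0)$ with $x_0\leq\infty$, and
$[U]_{\mathcal O}\leq\delta_0$. Then the solution that is square integrable
at $-\infty$ satisfies, on $\mathcal O$,
\begin{equation}\label{E:Weyl}
|g_U|+|b|+\bigl|w-\sqrt{\rho-\mu^2}\bigr|
\leq C\int_{\mathcal O}e^{-c_0|x-y|}\bigl(e(U)^{1/2}+|\rho_x|\bigr)(y)\,dy .
\end{equation}
The same holds on right half-lines, for the solution that is square
integrable at $+\infty$, with $w+\sqrt{\rho-\mu^2}$ on the left side.
\end{lemma}
\begin{proof}
Let $\env_U$ denote the integral in \eqref{E:Weyl}; it is $O(\delta_0)$.
The Sobolev inequality on unit intervals gives $|g_U|\leq C\env_U$, so
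$U\neq0$. Put $\xi=\vartheta-\arg U$. Then \eqref{E:polar} is equivalent to
\[
\mu-b+iw=|U|e^{-i\xi},\qquad \xi_x=2\mu-2|U|\cos\xi-k_U .
\]
For $\tilde\xi=\xi+\arccos(\mu/\sqrt\rho)$ the differential equation reads
\[
\tilde\xi_x+2\sqrt{\rho-\mu^2}\,\tilde\xi
=O\bigl(\tilde\xi^2+e(U)^{1/2}+|\rho_x|\bigr),
\]
and the right side has derivative $O(|\tilde\xi|+|g_U|)$ in $\tilde\xi$.
Since $\env_U(y)\leq e^{c_0|x-y|}\env_U(x)$, Duhamel's formula from $-\infty$
is a contraction in the supremum norm on $\{|\tilde\xi|\leq C\env_U\}$.
The fixed point obeys \eqref{E:Weyl}. It has $w\geq2c_0$, so it is the
square-integrable solution. The right half-line is treated in the same way
from $+\infty$, with the opposite sign of the arccosine.
\end{proof}

Now let $\vartheta,w$ be any smooth real functions of $(x,t)$, let
$\mu=\mu(t)$, and define $U$ by \eqref{E:polar}. Put
\[
\mathcal A=\vartheta_t-2w_x+4b^2+2g_U,\qquad
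\mathcal B=w_t+\partial_x\bigl(2(\mu+b)w+b_x\bigr).
\]
Substitution, using $g_U=(\mu-b)^2+w^2-\rho$, gives the Miura-type identity
\begin{equation}\label{E:Miura}
e^{-i\vartheta}(U_t-iU_{xx}+2ig_UU)
=-\bigl(\tfrac12\mathcal A_x+w\mathcal A+\rho_x-\dot\mu\bigr)
+i\bigl(\mathcal B+(\mu-b)\mathcal A\bigr).
\end{equation}

\subsection{The transformed field and its exact equation}
The operator $L_u^2$ is a relatively compact perturbation of
$1-\partial_x^2$. The spectrum of $L_u$ in $(-1,1)$ therefore consists of
isolated simple eigenvalues. An eigenvalue $\lambda(t)$ and its normalized
eigenfunction $\psi(t)$ continue smoothly in time as long as
$|\lambda|\leq\mu_*$. Let $\vartheta,b,w$ be their polar variables, and define
\begin{equation}\label{E:v}
\begin{gathered}
M=\int_x^\infty|\psi|^2,\qquad \gamma=\frac{|\psi|^2}{M},\qquad
\omega=w+\gamma,\qquad \omega_0=\sqrt{\rho-\lambda^2},\\
v=u+i\gamma e^{i\vartheta}=e^{i\vartheta}(\lambda-b+i\omega).
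\end{gathered}
\end{equation}
The center and the depth are defined by $M(a)=\frac12$ and
$\kappa=\omega_0(a)$. We abbreviate $g_v,k_v,p_v$ to $g,k,p$.
Differentiation gives
\begin{equation}\label{E:gamma}
\gamma_x=\gamma(2w+\gamma)=\gamma(2\omega-\gamma),\qquad
g=g_u+\gamma_x,\qquad v_x=u_x+e^{i\vartheta}(i\gamma_x-2b\gamma).
\end{equation}
Together with \eqref{E:polar}, these identities give
$e(v)-e(u)=(2b^2\gamma)_x+2\gamma_x(\gamma_x+w_x+w^2-\omega_0^2)$, that is,
\begin{equation}\label{E:energy-difference}
e(v)-e(u)=H_x+2\gamma\rho_x,\qquad
H=2\gamma\bigl(\tfrac13\gamma^2+w\gamma+w^2+b^2-\omega_0^2\bigr).
\end{equation}
We also have
\begin{equation}\label{E:gamma-integral}
\gamma(x)^{-1}=\int_x^\infty\exp\Bigl(2\int_x^yw\Bigr)dy,
\qquad\text{so that}\qquad 0<\gamma\leq2\|u\|_\infty .
\end{equation}
Apply Lemma~\ref{L:Weyl} to $u$ on distant half-lines. With
$\omega_\infty=\sqrt{1-\lambda^2}$, the triple $(b,w,\gamma)$ tends to
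$(0,\omega_\infty,0)$ at $-\infty$ and to $(0,-\omega_\infty,2\omega_\infty)$
at $+\infty$. The convergence is locally uniform in time, and by
\eqref{E:polar} and \eqref{E:gamma} all spatial derivatives of the triple
tend to zero. Hence $[v]_{\mathbb R}$ is continuous in time, and the
integrations by parts in Sections~\ref{S:interior} and~\ref{S:exterior}
produce no terms at infinity. Integrating \eqref{E:energy-difference} gives
\begin{equation}\label{E:energy-exact}
E(u)=E(v)+\frac83\omega_0(x_0)^3
-2\int\bigl(\gamma-2\omega_0\mathbf 1_{x>x_0}\bigr)\rho_x\,dx
\qquad\text{for every }x_0 .
\end{equation}

\begin{lemma}[Forced equation]\label{L:forced}
We have $\dot\lambda=\int\rho_x|\psi|^2$ and
\begin{equation}\label{E:forced}
v_t=i(v_{xx}-2gv)+F,\qquad F=e^{i\vartheta}(i\Gamma-\Pi),
\end{equation}
where
\[
\Pi=\frac2M\int_x^\infty(\rho_x-\dot\lambda)|\psi|^2,\qquad
\Gamma=\gamma_t+2\partial_x\bigl((\lambda+b)\gamma\bigr).
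\]
With $\mathcal Rf(x)=2\int_x^\infty\exp(-2\int_x^y\omega)f(y)\,dy$,
\begin{equation}\label{E:Pi-Gamma}
\Pi_x=\mathcal R(\gamma\rho_{xx}),\qquad
\Gamma=\mathcal R((\lambda-b)\Pi),\qquad
\Gamma_x=2\omega\Gamma-2(\lambda-b)\Pi .
\end{equation}
\end{lemma}
\begin{proof}
For $U=u$, identity \eqref{E:Miura} gives
\[
(|\psi|^2\mathcal A)_x=-2(\rho_x-\dot\lambda)|\psi|^2,\qquad
\mathcal B=-(\lambda-b)\mathcal A .
\]
The function $|\psi|^2\mathcal A$ vanishes at both ends, because
$|\psi|^2|\vartheta_t|\leq C|\psi||\psi_t|$. This gives the formula for
$\dot\lambda$ and $\gamma\mathcal A=\Pi$. Replacing $w$ by $\omega$ leaves
$\mathcal A$ unchanged, by \eqref{E:gamma}, and adds $\Gamma$ to $\mathcal B$.
Thus \eqref{E:Miura} for $U=v$ is \eqref{E:forced}.

Next, $\Pi_x=\gamma(\Pi-2\rho_x+2\dot\lambda)$ is bounded, and a second
differentiation gives $\Pi_{xx}=2\omega\Pi_x-2\gamma\rho_{xx}$. This is the
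first formula in \eqref{E:Pi-Gamma}. Since $(\log\gamma)_x=2w+\gamma$, we
have $(\Gamma/\gamma)_x=2\mathcal B+\Gamma$, which is the third formula.
Its integrating factor is $M/\gamma$. At $+\infty$ we have
$M\gamma_t/\gamma=\gamma^{-1}(|\psi|^2)_t-M_t\to0$, and hence
$M\Gamma/\gamma\to0$. Integration gives the second formula.
\end{proof}

\subsection{Initial data and modulation estimates}
\begin{lemma}[Initial decomposition]\label{L:initial}
Under \eqref{E:data}, $L_{u(0)}$ has an eigenvalue $\lambda(0)\to\Lambda_0$.
For this eigenvalue,
\[
ha(0)\to A_0,\qquad E(v(0))\to0,\qquad \int_{|hx|\geq1}e(u(0))\to0 .
\]
\end{lemma}
\begin{proof}
Put $x_0=A_0/h$. The vector $\sech(\kappa_0y)(i,1)$ is an eigenfunction for
the potential $q_{\kappa_0,\Lambda_0}$, with eigenvalue $\Lambda_0$. Its
translate to $x_0$ is an approximate eigenfunction of the self-adjoint
operator $L_{u(0)}$. This gives $\lambda(0)$.

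Let $\epsilon>0$. By \eqref{E:data} and weak lower semicontinuity, there is
$L$ such that $\int_{|x-x_0|>L}e(u(0))\leq\epsilon^2$ for small $h$. This
proves the last limit. Lemma~\ref{L:Weyl} gives $w=\mp\omega_0+O(\epsilon)$
for $\pm(x-x_0)>L$. By \eqref{E:gamma-integral},
\[
\gamma=2\omega_0+O(\epsilon)\quad(x>x_0+L),\qquad
\gamma\leq Ce^{-c_0(x_0-L-x)}\quad(x<x_0-L).
\]
Since $\gamma=-(\log M)_x$, the median $a(0)$ stays within a bounded
distance of $x_0$. Also $\|\rho_x\|_1\leq C$ and $\|\rho_x\|_\infty\leq Ch$,
so the integral in \eqref{E:energy-exact} is $O(\epsilon)+o(1)$.
Hence $E(v(0))\to0$.
\end{proof}

Choose a compact interval $I\subset\mathcal J$ whose interior contains
$[\hat\kappa(S),\kappa_0]$, and a small $\delta>0$ independent of $h$.
Let $t_h\leq Sh^{-2}$ be the largest time such that
\begin{equation}\label{E:bootstrap}
[v(t)]_{\mathbb R}\leq\delta,\qquad \kappa(t)\in I
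\qquad(0\leq t\leq t_h).
\end{equation}
The second condition implies $|\lambda|<\mu_*$ and $|ha|<1$. From now on
$0\leq t\leq t_h$, and $h$ is small in terms of $\delta$. Define
\begin{gather*}
\env(x)=\int e^{-c_0|x-y|}\bigl(e(v)^{1/2}+h\mathbf 1_{|hy|\leq1}\bigr)dy,
\qquad \ell(x)=e^{-c_0(|x|-1/h)_+},\\
\mathsf D(t)=1+h^{-1}\int_{|hx|\leq5}e(v)\,dx .
\end{gather*}
Then $h\ell\leq C\env\leq C\delta$. By \eqref{E:energy-exact} and the bound on
$\gamma$, $E(v)\leq C$. Young's and Cauchy's inequalities now give
\begin{equation}\label{E:env}
\|\env\|_2\leq C,\qquad \int_{|hx|\leq4}\env^2\leq Ch\mathsf D,\qquad
\int\ell\,\bigl(\env+e(v)^{1/2}\bigr)\leq C\mathsf D^{1/2}\leq Ch^{-1/2}.
\end{equation}
Finally, put
\[
\Phi=\Im\frac Fv=\frac{(\lambda-b)\Gamma+\omega\Pi}{|v|^2},\qquad
\Gamma_0=\frac{\lambda\Pi}{\omega_0}.
\]

\begin{lemma}[Modulation]\label{L:modulation}
Under \eqref{E:bootstrap},
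\begin{gather}
|g|+|b|+|\omega-\omega_0|\leq C\env,\qquad
|\gamma-2\omega_0\mathbf 1_{x>a}|+|\gamma_x|
\leq C\bigl(\env+e^{-c_0|x-a|}\bigr),\label{E:mod-fields}\\
|\Pi_x|\leq Ch^2\ell,\qquad
|\Pi_x-2\rho_{xx}\mathbf 1_{x>a}|\leq Ch^2\bigl(\env+h+e^{-c_0|x-a|}\bigr),
\label{E:mod-Pi}\\
\gamma+h^{-1}|\Pi|\leq Ce^{-c_0(a-x)_+},\qquad
|\Gamma-\Gamma_0|+|\Phi-\Pi/\omega_0|\leq Ch\env .\label{E:mod-Gamma}
\end{gather}
Moreover,
\begin{equation}\label{E:mod-parameters}
|\dot a-2\lambda|\leq C\env(a),\qquad |\dot\lambda-\rho_x(a)|\leq Ch^2,\qquad
E(u)=E(v)+\tfrac83\kappa^3+O(h^{1/2}).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{E:v}, $(\vartheta,\omega)$ are the polar variables of the solution
$\psi/M$ of the spectral problem for $v$. This solution is square integrable
at $-\infty$, so Lemma~\ref{L:Weyl} gives the first bound, and
$\omega\geq2c_0$. Put $J=M^{-1}-1$. Then $J_{xx}=2\omega J_x$, so
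$J/J_x=\int_{-\infty}^x\exp(-2\int_y^x\omega)\,dy$. Consequently
\begin{equation}\label{E:J}
\frac{J_x}{J}=2\omega_0+O(\env),\qquad J(a)=1,\qquad
\gamma=\frac{J_x}{1+J}.
\end{equation}
This gives the bounds on $\gamma$, and \eqref{E:gamma} gives the bound on
$\gamma_x$. It also gives
$|\psi|^2+|M-\mathbf 1_{x<a}|\leq Ce^{-c_0|x-a|}$. The estimate on
$\dot\lambda$ follows. Since $\int(\rho_x-\dot\lambda)|\psi|^2=0$, we also get
$|\Pi|\leq Ch(1-M)$.

The operator $\mathcal R$ preserves, up to a constant, bounds by
$\env$, $\ell$, $e^{-c_0|x-a|}$ and $e^{-c_0(a-x)_+}$. Also
$\mathcal R\omega=1$. Thus \eqref{E:Pi-Gamma} and \eqref{E:mod-fields} give
\eqref{E:mod-Pi}, as well as $|\Gamma|\leq Che^{-c_0(a-x)_+}$. Next,
\begin{equation}\label{E:Gamma-difference}
(\partial_x-2\omega)(\Gamma-\Gamma_0)
=-\partial_x\Gamma_0+2(\omega-\omega_0)\Gamma_0+2b\Pi=O(h\env).
\end{equation}
This bounds $\Gamma-\Gamma_0$, and then $\Phi-\Pi/\omega_0$.

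Since $\gamma=-(\log M)_x$, integration of the definition of $\Gamma$ gives
$M_t/M=2(\lambda+b)\gamma-\int_{-\infty}^x\Gamma$. At $x=a$ we have
$\dot a=M_t/(M\gamma)$, $\gamma\geq c_0$ and $\env\geq h/C$. This proves the
estimate on $\dot a$. The last assertion follows from
\eqref{E:energy-exact} with $x_0=a$, using $\|\rho_x\|_2\leq Ch^{1/2}$.
\end{proof}

\section{The interior virial}\label{S:interior}
By \eqref{E:Pi-Gamma}, $2\Re(\bar vF)=\Gamma_x$. The hydrodynamic form of
\eqref{E:forced} is therefore
\begin{equation}\label{E:hydro}
g_t+2(nk)_x=\Gamma_x,\qquad
k_t+\Bigl(2g+k^2-\frac12(\log n)_{xx}-\frac{|v|_x^2}{n}\Bigr)_x=\Phi_x,
\end{equation}
where $n=|v|^2$. The forcing has size $h$ on an entire half-line. The next
lemma shows that it changes the energy and momentum only near the well.

\begin{lemma}[Balance laws]\label{L:balance}
The work $\mathsf W=h^{-2}\frac d{dt}E(v)$ is given by
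\begin{equation}\label{E:work}
h^2\mathsf W=2\int\Bigl\{\Pi_x\bigl(b_x+2b\omega+2\lambda(\omega-\omega_0)\bigr)
+\rho_x(\Gamma-\Gamma_0)\Bigr\}dx ,
\end{equation}
and $|\mathsf W|\leq C\mathsf D^{1/2}$. With
$\mathcal T=(2+\rho/n)|v|_x^2+(2n-\rho)k^2+g^2$,
\begin{equation}\label{E:momentum}
p_t+\mathcal T_x=\rho_x\Bigl(\frac{|v|_x^2}{n}-k^2\Bigr)
+\frac12\bigl(n_{xxx}-\rho(\log n)_{xxx}\bigr)+\partial_xf_1+f_2,
\end{equation}
where $|f_1|\leq Ch\env^2$ and $|f_2|\leq Ch^2\ell\env$.
\end{lemma}
\begin{proof}
We use \eqref{E:polar} for $v$, the last identity in \eqref{E:Pi-Gamma}, and
\begin{equation}\label{E:g}
g+2\lambda b=b^2+\omega^2-\omega_0^2 .
\end{equation}
The forcing contributes $2\Re(\bar v_xF_x)+2g\Gamma_x$ to $\partial_te(v)$.
Since
\[
F_x=e^{i\vartheta}\bigl(-\Pi_x-2b\Gamma+2i(\omega\Gamma-\lambda\Pi)\bigr),
\]
half of this contribution equals
\[
(b_x+2b\omega)\Pi_x+\Gamma(b^2+\omega^2)_x
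+(g+2\lambda b)\Gamma_x-2\lambda\Pi\omega_x .
\]
By \eqref{E:g} and $2\omega_0\partial_x\omega_0=\rho_x$, it differs from the
integrand in \eqref{E:work} by the derivative of
$\Gamma(b^2+\omega^2-\omega_0^2)-2\lambda\Pi(\omega-\omega_0)$. This proves
\eqref{E:work}. The bound follows from $|b_x+2b\omega|\leq|v_x|$,
Lemma~\ref{L:modulation} and \eqref{E:env}.

For the momentum, write $p=nk-\rho k$ and combine \eqref{E:hydro} with
\[
(nk)_t=\tfrac12n_{xxx}-2(|v_x|^2)_x-2ng_x+(n\Phi)_x+2\Im(\bar Fv_x).
\]
Here $\Im(\bar Fv_x)=(b\Gamma)_x-\Pi\omega_x$. We obtain
\eqref{E:momentum} with
\[
f_1=g\Phi+2b\Gamma-2\Pi(\omega-\omega_0),\qquad
f_2=2\Pi_x(\omega-\omega_0)+\rho_x(\Phi-\Pi/\omega_0).
\]
Lemma~\ref{L:modulation} bounds $f_2$. It also gives
\[
f_1=\frac{\Pi}{\omega_0}\bigl(g+2\lambda b-2\omega_0(\omega-\omega_0)\bigr)
+O(h\env^2),
\]
and by \eqref{E:g} the expression in parentheses is
$b^2+(\omega-\omega_0)^2$.
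\end{proof}

\begin{proposition}[Local energy bound]\label{P:interior}
We have $h^2\int_0^{t_h}\mathsf D\,dt\leq C$.
\end{proposition}
\begin{proof}
Let $\varphi$ be smooth and nondecreasing, with $\varphi'$ compactly
supported and $\varphi(z)=e^{Nz}$ on $[-5,5]$. Test \eqref{E:momentum} with
$\varphi(hx)$. For small $\delta$ we have $\mathcal T\geq c\,e(v)$. For large
$N$, half of $\int h\varphi'\mathcal T$ therefore absorbs the term with
$\rho_x$. After three integrations by parts, the third derivatives
contribute $O(h^3)$ on a set of length $O(h^{-1})$. By \eqref{E:env},
$f_1$ and $f_2$ contribute $O(h^2)$ and $O(h^2\mathsf D^{1/2})$. Thus
\[
\frac d{dt}\int\varphi(hx)p\,dx\geq ch^2\mathsf D-Ch^2 .
\]
Since $\int|p|\leq CE(v)\leq C$ and $t_h\leq Sh^{-2}$, the claim follows by
integration.
\end{proof}

\section{The exterior virial and its coercivity}\label{S:exterior}
Outside the well we work with $u$ itself, which solves the equation with
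$\rho=1$ there. By \eqref{E:gamma} and \eqref{E:mod-fields},
\begin{equation}\label{E:u-exterior}
e(u)^{1/2}\leq e(v)^{1/2}+C\bigl(\env+e^{-c_0|x-a|}\bigr).
\end{equation}
Hence $[u]\leq C\delta$ on the two half-lines $|hx|>3/2$. We give the
construction on the left half-line. On the right, we apply it to $u(-x,t)$
and transfer the resulting densities back by reflection.

Apply Lemma~\ref{L:Weyl} with $\mu=0$ to the solution that decays at
$-\infty$. It gives
\begin{equation}\label{E:alpha-eta}
u=e^{i\theta}\bigl(\alpha+i(1+\eta)\bigr),\qquad \alpha=-\theta_x/2,\qquad
m:=\alpha^2+\eta^2\leq C\delta^2,\qquad g_u=2\eta+m .
\end{equation}
By \eqref{E:polar}, $|\alpha_x|+|\eta_x|\leq C(|u_x|+|\alpha|)$. Thus
\eqref{E:Weyl}, \eqref{E:u-exterior} and \eqref{E:env} give
\begin{equation}\label{E:m-bounds}
\int_{|hx|>3/2}m\leq C\int_{|hx|>3/2}e(u),\qquad
\int_{2\leq|hx|\leq3}(m+\alpha_x^2+\eta_x^2)\leq Ch\mathsf D .
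\end{equation}

\subsection{The coercive density}
Set
\[
\sigma=\tfrac12(\alpha+\eta),\qquad d=\alpha-\eta,\qquad
Z=\sigma_x+2d,\qquad r=|d|^{2/3},\qquad \Sigma=Z^2+d_x^2+\sigma^4+r^4 .
\]
We write $f\equiv\tilde f$ if $f-\tilde f$ is the $x$ derivative of a $C^1$
function of $(\alpha,\eta)$ that is $O(m)$.

\begin{lemma}[Sum of squares]\label{L:squares}
If $\delta$ is small, then on the left half-line
$e(u)+4p_u+4m\equiv\mathfrak n$ for a function $\mathfrak n\geq c\Sigma$.
\end{lemma}
\begin{proof}
From \eqref{E:polar} and
$k_u=-2\alpha-\partial_x\arctan(\alpha/(1+\eta))$,
\[
e(u)\equiv\alpha_x^2+\eta_x^2-6\alpha^2\eta_x+4\alpha^2(1+g_u)+g_u^2,\qquad
p_u\equiv-2\alpha g_u-2\eta\alpha_x .
\]
Insert $g_u=2\eta+m$ and sort $e(u)+4p_u+4m$ by degree. The quadratic part is
\[
\alpha_x^2+\eta_x^2+8(\alpha-\eta)^2-8\eta\alpha_x\equiv2Z^2+\tfrac12d_x^2 .
\]
The cubic part is
\[
-6\alpha^2\eta_x+8\alpha^2\eta+4\eta m-8\alpha m
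\equiv6\sigma^2d_x+6\sigma dd_x-4\sigma^2Z-4\sigma d^2-4d^3 .
\]
The quartic part is $4\alpha^2m+m^2=12\sigma^4+O(|d|m^{3/2})$.

Let $\approx$ denote the relation $\equiv$ up to an error
$O(\delta^{1/3}\Sigma)$. Since $|d|=r^{3/2}$ and
$|\sigma|+r\leq C\delta^{2/3}$, the terms $\sigma dd_x$, $d^3$, $|d|m^{3/2}$,
$\sigma dZ$ and $rdZ$ are such errors. Differentiating $\sigma^2d$,
$\sigma rd$ and $r^2d$, with $\sigma_x=Z-2d$, gives
\begin{equation}\label{E:null}
\sigma^2d_x\approx4\sigma r^3,\qquad \sigma rd_x\approx\tfrac65r^4,\qquad
r^2d_x\approx0 .
\end{equation}
The first relation yields
\[
e(u)+4p_u+4m\approx2(Z-\sigma^2)^2+\tfrac12d_x^2+20\sigma r^3+10\sigma^4 .
\]
Expanding and using all three relations in \eqref{E:null}, we find
\begin{align*}
\tfrac12d_x^2+20\sigma r^3+10\sigma^4
\approx{}&\tfrac12\bigl(d_x+4\sigma^2-\tfrac32\sigma r-\tfrac74r^2\bigr)^2
+2\bigl(\sigma^2+\tfrac32\sigma r+\tfrac14r^2\bigr)^2\\
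&+r^2\bigl(\tfrac38\sigma^2-\tfrac18\sigma r+\tfrac{23}{160}r^2\bigr).
\end{align*}
The quadratic form in the last line is positive definite. The sum of
$2(Z-\sigma^2)^2$ and these three terms therefore vanishes only when
$r=\sigma=d_x=Z=0$. By homogeneity it is at least $2c\Sigma$, and it absorbs
the errors when $\delta$ is small.
\end{proof}

\subsection{The functional and its flux}
Let $\zeta(z)$ be smooth, even and nondecreasing in $|z|$, with $\zeta=0$ for
$|z|\leq2$ and $\zeta=1$ for $|z|\geq3$. In integrals over $x$ it is
evaluated at $hx$. Define
\begin{equation}\label{E:N}
\mathcal N(t)=E(v)+4\int\zeta\,\bigl(m-\sgn(x)\,p_u\bigr)\,dx ,
\end{equation}
and, on the left half-line,
\[
\mathcal Q=\alpha_x^2+3\eta_x^2+4\alpha^2+4\eta^2
-4\alpha\eta-2\eta\alpha_x+2\alpha\eta_x .
\]
This form is positive definite in $(\alpha,\eta,\alpha_x,\eta_x)$, since
\[
|4\alpha\eta|\leq2\alpha^2+2\eta^2,\qquad
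|2\eta\alpha_x|\leq\tfrac32\eta^2+\tfrac23\alpha_x^2,\qquad
|2\alpha\eta_x|\leq\alpha^2+\eta_x^2 .
\]

\begin{proposition}[Exterior virial]\label{P:exterior}
We have $\mathcal N(0)\to0$ and
\begin{equation}\label{E:N-lower}
\mathcal N\geq\int(1-\zeta)e(v)+c\int\zeta\Sigma-Ch^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{E:N-derivative}
\dot{\mathcal N}=h^2(\mathsf W-\mathsf F)+O(h^3\mathsf D),\qquad
\mathsf F\geq\frac4{h^2}\int|\zeta_x|\,(1-C\sqrt m)\,\mathcal Q\,dx\geq0 .
\end{equation}
\end{proposition}
\begin{proof}
The initial limit follows from Lemma~\ref{L:initial} and \eqref{E:m-bounds}.
On the support of $\zeta_x$, the function $H$ in \eqref{E:energy-difference}
differs from its limit at the corresponding infinity by
$O(\env+e^{-c_0/h})$. Hence $\int\zeta(e(v)-e(u))=O(h^{1/2})$.
Lemma~\ref{L:squares} now gives \eqref{E:N-lower}, since the exact derivative
contributes $O(h\int m)=O(h)$.

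For the time derivative, apply \eqref{E:Miura} to \eqref{E:alpha-eta}. It
gives $\mathcal A_x+2(1+\eta)\mathcal A=0$. The fixed point in
Lemma~\ref{L:Weyl} depends smoothly on $t$ in the supremum norm, so
$\mathcal A$ is bounded as $x\to-\infty$. Therefore
$\mathcal A=\mathcal B=0$, that is,
\[
\alpha_t=(2\alpha^2+g_u-\eta_x)_x,\qquad
\eta_t=(2\alpha(1+\eta)+\alpha_x)_x .
\]
It follows that
\[
m_t+j_x=0,\qquad j=-4\alpha\eta-2\eta\alpha_x+2\alpha\eta_x-4\alpha m .
\]
The momentum $p_u$ satisfies \eqref{E:momentum} with $\rho=1$ and
$f_1=f_2=0$; let $\mathcal T_u$ be its flux. To first order,
$|u|_x=\eta_x$, $k_u=-2\alpha-\alpha_x$ and $g_u=2\eta$, with errors
$O(\sqrt{m\mathcal Q})$. Thus
\[
\mathcal T_u+j=\mathcal Q+2(\alpha^2)_x+O(\sqrt m\,\mathcal Q).
\]
The left half of the integral term in \eqref{E:N} has time derivative
\[
-4\int_{x<0}|\zeta_x|(\mathcal T_u+j)
-2\int_{x<0}\zeta_{xxx}\bigl(|u|^2-1-\log|u|^2\bigr).
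\]
The second integral is $O(h^3)$. In the first, $2(\alpha^2)_x$ contributes
$O(h^3\mathsf D)$, by an integration by parts and \eqref{E:m-bounds}. The
remaining terms from the two half-lines define $-h^2\mathsf F$.
\end{proof}

\section{Averaging the work}\label{S:average}
Fix $\chi\in C_c^\infty(0,1)$ with $\chi\geq0$ and $\int\chi=1$. For $T\geq1$
and a window $[t_0,t_0+T/h]\subset[0,t_h]$, use the variables
$\tau=h(t-t_0)$ and $z=hx$, and put
\[
\langle\mathsf X\rangle=\frac1T\int_0^T\chi(\tau/T)\,\mathsf X\,d\tau,\qquad
\mathsf D_0=\frac1T\int_0^T\mathsf D\,d\tau .
\]
Given a solution of \eqref{E:Newton} with depth in $I$, let
\[
\Omega=\sqrt{R(z)-\Lambda^2},\qquad
\Pi_0=2\bigl(R'(z)-R'(A)\bigr)\mathbf 1_{z>A},\qquad
f=\partial_z(\Pi_0/\Omega).
\]
The function $f$ is bounded and supported in $|z|\leq1$. For a pair $(G,K)$,
with $Y_\pm$ as in \eqref{E:Y}, define
\begin{gather*}
W=\Bigl\langle2\int(\Lambda G+RK)f\,dz\Bigr\rangle,\\
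\mathrm{Out}=\Bigl\langle\int|\zeta'|\,Y_{\sgn z}^2\,dz\Bigr\rangle,\qquad
\mathrm{In}=\Bigl\langle\int|\zeta'|\,Y_{-\sgn z}^2\,dz\Bigr\rangle .
\end{gather*}

\begin{lemma}[Acoustic limit]\label{L:limit}
Fix $T$ and $D$, and take a sequence $h\to0$ of windows with
$\mathsf D_0\leq D$. Along a subsequence, $(ha,\lambda)$ converges uniformly
to a solution of \eqref{E:Newton} with depth in $I$, and
$h^{-1}(g,k)\rightharpoonup(G,K)$ in $L^2((0,T)\times(-4,4))$. The limit
satisfies $\|(G,K)\|_2^2\leq CDT$ and
\begin{equation}\label{E:limit-system}
G_\tau+2(RK)_z=\Lambda f,\qquad K_\tau+2G_z=f .
\end{equation}
Moreover,
\begin{equation}\label{E:limit-work}
\lim\langle\mathsf W\rangle=W,\qquad
\liminf\langle\mathsf F\rangle\geq\mathrm{Out}+3\,\mathrm{In}.
\end{equation}
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{E:mod-parameters} and
$\env(a)^2\leq Ch\mathsf D$. By \eqref{E:env}, $\env/h$ and $e(v)^{1/2}/h$
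have squared norm at most $CDT$ in $L^2((0,T)\times(-4,4))$. We use two
consequences repeatedly. A quadratic expression in quantities of this size,
divided by $h$, tends to zero in $L^1$. If $X=O(\env)$, then
$X_x/h=\partial_zX$ tends to zero in distributions.

By \eqref{E:mod-Pi} and \eqref{E:mod-Gamma}, the following limits are strong
in $L^2$:
\[
\frac{\Pi_x}{h^2}\to\partial_z\Pi_0,\qquad \frac\Pi h\to\Pi_0,\qquad
\frac\Gamma h\to\frac{\Lambda\Pi_0}{\Omega},\qquad
\frac\Phi h\to\frac{\Pi_0}{\Omega}.
\]
Dividing \eqref{E:hydro} by $h^2$ and passing to the limit gives
\eqref{E:limit-system}.

To compute the work, recall that $2b=k+\xi_x$, where
$\xi=-\arccos(\lambda/\sqrt\rho)+O(\env)$ by the proof of
Lemma~\ref{L:Weyl}. Put $\hat K=K-\Lambda\Omega_z/R$. Using also
\eqref{E:g} and \eqref{E:Gamma-difference}, we obtain the weak $L^2$ limits
\begin{gather*}
\frac{2b}h\rightharpoonup\hat K,\qquad
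\frac{b_x+2b\omega}h\rightharpoonup\Omega\hat K,\qquad
\frac{2(\omega-\omega_0)}h\rightharpoonup\frac{G+\Lambda\hat K}\Omega,\\
\frac{2\omega_0(\Gamma-\Gamma_0)}{h^2}\rightharpoonup
\Lambda f-\frac{\Pi_0}{\Omega^2}(\Lambda G+R\hat K).
\end{gather*}
Since $R'=2\Omega\Omega_z$, the integrand of \eqref{E:work}, divided by
$h^3$, converges weakly in $L^1$ to
\[
(\Lambda G+R\hat K)\Bigl(\frac{\partial_z\Pi_0}{\Omega}
-\frac{\Pi_0\Omega_z}{\Omega^2}\Bigr)+\Lambda\Omega_zf
=(\Lambda G+RK)f .
\]
The region $|z|>4$ contributes an exponentially small amount. This proves the
first limit in \eqref{E:limit-work}.

On each interval $2\leq|z|\leq3$, the functions $\gamma$ and $\arg(u/v)$
differ from functions of time alone by $O(\env+e^{-c_0/h})$. Thus
$h^{-1}(g_u,k_u)$ also converges weakly to $(G,K)$ there. On the left
interval, \eqref{E:m-bounds} and the first-order formulas for $g_u$ and $k_u$
give
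\[
h^{-1}(\alpha,\eta,\alpha_x,\eta_x)\rightharpoonup(-K/2,\,G/2,\,0,\,0).
\]
Multiplication by $(1-C\sqrt m)^{1/2}$, which is bounded and tends to $1$ in
measure, does not change this limit. At the limit,
$4\mathcal Q=4G^2+4K^2+4GK=Y_-^2+3Y_+^2$. Reflection exchanges $Y_+$ and
$Y_-$. The second assertion in \eqref{E:limit-work} now follows from
\eqref{E:N-derivative} by weak lower semicontinuity.
\end{proof}

\begin{lemma}[Work and incoming flux]\label{L:linear}
Let $D,T\geq1$. Suppose $(G,K)$ solves \eqref{E:limit-system} on
$(0,T)\times(-4,4)$ for an orbit of depth $\kappa\in I$, and
$\|(G,K)\|_2^2\leq DT$. Then
\begin{equation}\label{E:linear}
W=\mathrm{Out}-\mathrm{In}+O(D/T),\qquad
|W-\mathcal P(\kappa)|^2\leq C\,\mathrm{In}+CD/T .
\end{equation}
\end{lemma}
\begin{proof}
The quadratic identities below hold for $L^2$ solutions by mollification in
$\tau$. The energy identity is
\[
(G^2+RK^2)_\tau+(Y_+^2-Y_-^2)_z=2(\Lambda G+RK)f .
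\]
Testing it with $T^{-1}\chi(\tau/T)(1-\zeta)$ gives the first assertion.

To relate \eqref{E:limit-system} to \eqref{E:acoustic}, put
\[
(G_1,K_1)=\mathbf 1_{z>A}\Bigl(\frac{R'}\Omega,\frac{\Lambda R'}{R\Omega}\Bigr)
=\mathbf 1_{z>A}\,\partial_z\Bigl(2\Omega,\,2\arccos\frac\Lambda{\sqrt R}\Bigr).
\]
Using \eqref{E:Newton} and $B'=\kappa R'(A)/R(A)$, we find
\[
\partial_\tau G_1+2(RK_1)_z=\Lambda f,\qquad
\partial_\tau K_1+2\partial_zG_1=f+2B'\delta(z-A).
\]
Hence $(G_\kappa+G_1,K_\kappa+K_1)$ is a periodic solution of
\eqref{E:limit-system}, equal to $(G_\kappa,K_\kappa)$ for $|z|\geq1$. Its
incoming flux vanishes. Its outgoing flux is $\mathcal P(\kappa)+O(1/T)$,
because the periods are bounded for $\kappa\in I$. By the first assertion,
its work is $\mathcal P(\kappa)+O(1/T)$.

Let $\tilde Y$ be the characteristic variables of the difference between
$(G,K)$ and this periodic solution. They satisfy
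\[
\partial_\tau\frac{\tilde Y_\pm^2}{2\sqrt R}\pm\partial_z\tilde Y_\pm^2
=\pm\frac{R'}{2R}\tilde Y_+\tilde Y_- .
\]
Test these identities with $T^{-1}\chi(\tau/T)(1-\zeta)(e^{3N}\mp e^{Nz})$,
where $N=1+\|R'\|_\infty$, and add. Differentiation of $e^{Nz}$ produces
$N(1-\zeta)e^{Nz}|\tilde Y|^2$, which dominates the cross term. The terms
with $\zeta'$ have a favorable sign on the outgoing components. Thus
\[
\Bigl\langle\int_{-1}^1|\tilde Y|^2\,dz\Bigr\rangle\leq C\,\mathrm{In}+CD/T .
\]
Since $W$ is linear in $(G,K)$, the Cauchy--Schwarz inequality completes the
proof.
\end{proof}

\begin{proposition}[Averaged differential inequality]\label{P:average}
Let $\Psi(y)=\min\{|y|,y^2\}$. There is $c_*>0$ such that, for every
$\epsilon>0$, one can choose $T$ so that for all small $h$ and every window,
\begin{equation}\label{E:average}
c_*\Psi\bigl(\langle\mathsf W\rangle-\mathcal P(\kappa(t_0))\bigr)
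\leq\langle\mathsf F-\mathsf W\rangle+\epsilon\mathsf D_0 .
\end{equation}
\end{proposition}
\begin{proof}
Choose $c_*\leq1$ so that $c_*C\leq4$, with $C$ from \eqref{E:linear}. We
have $\mathsf F\geq0$, $\mathsf D_0\geq1$ and
$|\langle\mathsf W\rangle|\leq C\mathsf D_0^{1/2}$. Therefore
\eqref{E:average} holds whenever $\mathsf D_0\geq D$, for a constant $D$
depending on $\epsilon$ but not on $T$.

Along any sequence $h\to0$ of windows with $\mathsf D_0\leq D$,
Lemmas~\ref{L:limit} and~\ref{L:linear} and the continuity of $\mathcal P$
give a subsequence for which
\[
\liminf\langle\mathsf F-\mathsf W\rangle\geq4\,\mathrm{In}-CD/T
\geq c_*\lim\bigl|\langle\mathsf W\rangle-\mathcal P(\kappa(t_0))\bigr|^2-C'D/T .
\]
Choose $T$ with $C'D/T<\epsilon$. Then \eqref{E:average} cannot fail along
such a sequence.
\end{proof}

\section{Asymptotic conclusions and proof of the main theorem}\label{S:proof}
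All limits in this section are uniform for $0\leq t\leq t_h$.

\begin{proposition}[Improved bounds]\label{P:improved}
As $h\to0$,
\[
[v(t)]_{\mathbb R}\longrightarrow0,\qquad
\kappa(t)-\hat\kappa(h^2t)\longrightarrow0 .
\]
\end{proposition}
\begin{proof}
Fix $0<\epsilon<1$, take $T$ from Proposition~\ref{P:average}, and put
$t'=(t-T/h)_+$. By Fubini's theorem, $\mathsf F\geq0$ and
$|\mathsf W|\leq Ch^{-1/2}$,
\[
\int_0^{t'}\langle\mathsf F\rangle\,dt_0\leq\int_0^t\mathsf F,\qquad
h^2\Bigl|\int_0^{t'}\langle\mathsf W\rangle\,dt_0-\int_0^t\mathsf W\Bigr|
\leq CTh^{1/2}.
\]
Integrate \eqref{E:average} against $h^2dt_0$ over $[0,t']$.
Propositions~\ref{P:interior} and~\ref{P:exterior} give
\begin{equation}\label{E:closing}
\mathcal N(t)+c_*h^2\int_0^{t'}
\Psi\bigl(\langle\mathsf W\rangle-\mathcal P(\kappa(t_0))\bigr)\,dt_0
\leq C\epsilon+o(1).
\end{equation}
Since $\epsilon$ is arbitrary, \eqref{E:N-lower} shows that
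\[
\int(1-\zeta)e(v)+\int\zeta\Sigma\longrightarrow0 .
\]

The first term gives $[v]\to0$ on $\{\zeta\leq\frac23\}$. On the half-lines
$\{\zeta\geq\frac13\}$, the second term shows that
$\alpha,\eta,\alpha_x,\eta_x$ tend to zero in $L^2$ of each unit interval,
uniformly. Hence $[u]\to0$ there. On the right half-line,
Lemma~\ref{L:Weyl} and \eqref{E:gamma-integral} then show that $b$,
$w+\omega_0$ and $\gamma-2\omega_0$ tend to zero uniformly. On the left
half-line, $\gamma\to0$ by \eqref{E:mod-Gamma}. In both cases
\eqref{E:gamma} gives $[v]\to0$. This proves the first assertion.

By \eqref{E:closing}, \eqref{E:N-lower} and the Cauchy--Schwarz inequality,
\[
h^2\int_0^{t'}\bigl|\langle\mathsf W\rangle-\mathcal P(\kappa(t_0))\bigr|\,dt_0
\leq C\sqrt\epsilon+o(1).
\]
Since $E(v(t))=E(v(0))+h^2\int_0^t\mathsf W$ and $\epsilon$ is arbitrary, we
obtain $E(v(t))=h^2\int_0^t\mathcal P(\kappa)+o(1)$. Conservation of $E(u)$
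and \eqref{E:mod-parameters} now give
\begin{equation}\label{E:integral-law}
\tfrac83\kappa(t)^3=\tfrac83\kappa_0^3
-h^2\int_0^t\mathcal P(\kappa(t_0))\,dt_0+o(1).
\end{equation}
Along a subsequence, $h^2t_h$ converges, and the right side of
\eqref{E:integral-law} converges uniformly as a function of $s=h^2t$, by the
Arzel\`a--Ascoli theorem. The limit solves \eqref{E:law}. Since $\mathcal P$
is positive and continuous, that equation has a unique solution, by
separation of variables. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The assertion about $s_*$ is Proposition~\ref{P:power}, and the initial
parameters are given by Lemma~\ref{L:initial}. By
Proposition~\ref{P:improved}, for small $h$ we have
$[v(t_h)]_{\mathbb R}<\delta$, and $\kappa(t_h)$ lies in the interior of $I$.
Continuity forces $t_h=Sh^{-2}$, and \eqref{E:main-law} follows.

We also have $\|\env\|_\infty\to0$, so \eqref{E:mod-parameters} gives
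\eqref{E:main-Newton}. By \eqref{E:J} and \eqref{E:gamma},
\[
\gamma=\kappa\bigl(1+\tanh(\kappa(x-a))\bigr)+o(1),\qquad
\gamma_x=\kappa^2\sech^2(\kappa(x-a))+o(1)
\]
for bounded $x-a$. By \eqref{E:mod-fields}, the second formula holds
uniformly on $\mathbb R$. Since $|u|^2=\rho+g-\gamma_x$, this is the second
limit in \eqref{E:main-shape}. Finally $\vartheta_x=2b\to0$, so for bounded
$x-a$,
\[
u=e^{i\vartheta}\bigl(\lambda-b+i(\omega-\gamma)\bigr)
=-ie^{i\vartheta(a)}q_{\kappa,\lambda}(x-a)+o(1).
\]
The derivatives converge in $L^2(a-L,a+L)$, by the last identity in
\eqref{E:gamma} and $[v]_{\mathbb R}\to0$.
\end{proof}

\begin{corollary}[Arrival times]\label{C:exit}
Let $z\in(-1,1)$ satisfy $R(z)<\kappa_0^2$. Under the hypotheses of
Theorem~\ref{T:main}, with $S$ close to $s_*$ and $h$ small, the soliton
reaches the point $x=z/h$. The first time $t_z$ at which it does so satisfies
\[
h^2t_z\longrightarrow
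s_z:=\int_{\sqrt{R(z)}}^{\kappa_0}\frac{8\kappa^2}{\mathcal P(\kappa)}\,d\kappa .
\]
\end{corollary}
\begin{proof}
Let $s<s_z$. For small $h$ and $t\leq sh^{-2}$, \eqref{E:main-law} gives
$R(ha)\geq\kappa^2>R(z)$, so $ha\neq z$. Now let $s_z<s<S$. By
\eqref{E:main-law} and \eqref{E:main-Newton}, on bounded intervals of
$\tau=ht-s/h$ every subsequential limit of $(ha,\lambda)$ is an orbit of depth
$\hat\kappa(s)$. The range of its position, $\{R\geq\hat\kappa(s)^2\}$,
contains $z$ in its interior. Hence $ha=z$ at some time $sh^{-2}+O(h^{-1})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGSS} F.~B\'ethuel, P.~Gravejat, J.-C.~Saut and D.~Smets,
\emph{On the Korteweg--de Vries long-wave approximation of the
Gross--Pitaevskii equation I}, Int. Math. Res. Not. (2009), 2700--2748.

\bibitem{BGS} F.~B\'ethuel, P.~Gravejat and D.~Smets,
\emph{Asymptotic stability in the energy space for dark solitons of the
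Gross--Pitaevskii equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015),
1327--1381.

\bibitem{BA} Th.~Busch and J.~R.~Anglin,
\emph{Motion of dark solitons in trapped Bose--Einstein condensates},
Phys. Rev. Lett. 84 (2000), 2298--2301.

\bibitem{FGJS} J.~Fr\"ohlich, S.~Gustafson, B.~L.~G.~Jonsson and I.~M.~Sigal,
\emph{Solitary wave dynamics in an external potential},
Comm. Math. Phys. 250 (2004), 613--642.

\bibitem{Ga} C.~Gallo,
\emph{The Cauchy problem for defocusing nonlinear Schr\"odinger equations
with non-vanishing initial data at infinity},
Comm. Partial Differential Equations 33 (2008), 729--771.

\bibitem{GS} P.~Gravejat and D.~Smets,
\emph{Asymptotic stability of the black soliton for the Gross--Pitaevskii
equation}, Proc. Lond. Math. Soc. 111 (2015), 305--353.

\bibitem{HM1} J.~Holmer and N.~Malik,
\emph{Direct virial estimates and asymptotic stability of gray solitons},
arXiv:2611.40174.

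\bibitem{HM2} J.~Holmer and N.~Malik,
\emph{Effective dynamics of gray solitons in a slowly varying momentum
field}, arXiv:2611.40193.

\bibitem{HZ} J.~Holmer and M.~Zworski,
\emph{Soliton interaction with slowly varying potentials},
Int. Math. Res. Not. (2008), rnn026.

\bibitem{KV} R.~Killip and M.~Vi\c{s}an,
\emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019), 249--305.

\bibitem{KL} H.~Koch and X.~Liao,
\emph{Conserved energies for the one dimensional Gross--Pitaevskii equation:
low regularity case}, arXiv:2204.06293.

\bibitem{KP} V.~V.~Konotop and L.~Pitaevskii,
\emph{Landau dynamics of a grey soliton in a trapped condensate},
Phys. Rev. Lett. 93 (2004), 240403.

\bibitem{KS} M.~Kunze and H.~Spohn,
\emph{Radiation reaction and center manifolds},
SIAM J. Math. Anal. 32 (2000), 30--53.

\bibitem{MV} F.~Merle and L.~Vega,
\emph{$L^2$ stability of solitons for KdV equation},
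Int. Math. Res. Not. (2003), 735--753.

\bibitem{MP} T.~Mizumachi and D.~Pelinovsky,
\emph{B\"acklund transformation and $L^2$-stability of NLS solitons},
Int. Math. Res. Not. (2012), 2034--2067.

\bibitem{PPLA} N.~G.~Parker, N.~P.~Proukakis, M.~Leadbeater and C.~S.~Adams,
\emph{Soliton-sound interactions in quasi-one-dimensional Bose--Einstein
condensates}, Phys. Rev. Lett. 90 (2003), 220401.

\bibitem{PFK} D.~E.~Pelinovsky, D.~J.~Frantzeskakis and P.~G.~Kevrekidis,
\emph{Oscillations of dark solitons in trapped Bose--Einstein condensates},
Phys. Rev. E 72 (2005), 016615.

\bibitem{PK} D.~E.~Pelinovsky and P.~G.~Kevrekidis,
\emph{Dark solitons in external potentials},
Z. Angew. Math. Phys. 59 (2008), 559--599.

\bibitem{PKA} D.~E.~Pelinovsky, Yu.~S.~Kivshar and V.~V.~Afanasjev,
\emph{Instability-induced dynamics of dark solitons},
Phys. Rev. E 54 (1996), 2015--2032.

\bibitem{SW} A.~Soffer and M.~I.~Weinstein,
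\emph{Resonances, radiation damping and instability in Hamiltonian nonlinear
wave equations}, Invent. Math. 136 (1999), 9--74.

\bibitem{Te} G.~Teschl,
\emph{Deforming the point spectra of one-dimensional Dirac operators},
Proc. Amer. Math. Soc. 126 (1998), 2873--2881.

\bibitem{WG} D.~C.~Wadkin-Snaith and D.~M.~Gangardt,
\emph{Quantum gray solitons in confining potentials},
Phys. Rev. Lett. 108 (2012), 085301.

\bibitem{ZS} V.~E.~Zakharov and A.~B.~Shabat,
\emph{Interaction between solitons in a stable medium},
Sov. Phys. JETP 37 (1973), 823--828.
\end{thebibliography}
\end{document}
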